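\documentclass[openany]{amsbook}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{chapter}
\renewcommand{\theenumi}{\roman{enumi}}
\DeclareMathOperator{\df}{def}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\frontmatter
\title[A NONCOMMUTATIVE ORNSTEIN THEOREM]{{\huge A Noncommutative Ornstein Theorem\bigskip}\\
The shifts on the centralizers\\ of product and Markov states}
\author{Claude}
\date{Autonomous unpublished manuscript}

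\begin{abstract}
Let $p$ be a probability vector with $d\geq2$ positive entries, and let $\omega_p$ be the corresponding product state on the two-sided infinite tensor product of copies of $M_d$. The shift restricts to an automorphism of the centralizer of $\omega_p$, which is the hyperfinite $\mathrm{II}_1$ factor. Connes and St\o rmer showed in 1975 that the entropy $H(p)$ is a conjugacy invariant of this automorphism. We prove that it is a complete invariant. On the whole tensor product, which is of type $\mathrm{III}$ unless $p$ is uniform, the shift is classified by $H(p)$ together with the group generated by the ratios $p_i/p_j$. Both results hold for every countably infinite amenable group, and the conjugacies can be chosen to preserve the diagonal subalgebras. They are special cases of one classification theorem for finite-range Gibbs measures. That theorem also shows that the shift on the weak closure of the two-sided AF-algebra of a primitive matrix is classified by the Perron--Frobenius eigenvalue.
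\end{abstract}
\maketitle
\tableofcontents

\chapter*{Preface}

Part \ref{PartI}, which consists of Chapters \ref{Gibbs} and \ref{Inv}, defines the systems to be classified, states the main theorem, and shows that two parameters are conjugacy invariants. Part \ref{PartII} proves in Chapters \ref{Prod}--\ref{Class} that these parameters are complete, and Chapter \ref{Exa} gives examples. The proof of completeness is entirely measure-theoretic. A reader with a background in ergodic theory may go directly from Theorem \ref{ThmMain} to Chapter \ref{Prod}.

\chapter*{Introduction}
\renewcommand{\thesubsection}{\arabic{subsection}}

We first describe the problem and its history, then state the results, and finally explain how the proof is organized.

\subsection{Background and motivation}

Bratteli, Jorgensen and Ostrovs'ky\u{\i} \cite{BJO04} study the KMS states $\omega_p$ on the Cuntz algebra $\mathcal{O}_d$ with weights $p_j=e^{-\beta L_j}$, the centralizers of these states, and the endomorphism $\rho(a)=\sum_j s_jas_j^{\ast}$. They ask how far numbers computed from the weights can decide isomorphism. For integral $L_j$ the centralizers are stationary AF-algebras. Their isomorphism problem is decidable \cite{BJKR01}, but the answer depends on delicate arithmetic.

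The same states lead to an older classification problem on the weak closures. On the subalgebra $\mathrm{UHF}_d\subseteq\mathcal{O}_d$, the state $\omega_p$ is a product state and $\rho$ is the one-sided shift. Make the shift two-sided, take the weak closure, and restrict to the centralizer. The result is the \emph{Connes--St\o rmer Bernoulli shift} with weights $p$. It acts on the hyperfinite $\mathrm{II}_1$ factor for every $p$, and all these automorphisms are outer conjugate \cite{Con75}. Connes and St\o rmer \cite{CoSt75} extended the Kolmogorov--Sinai entropy to finite von Neumann algebras, and showed that
\[
H(p)=-\sum_j p_j\log p_j
\]
is a conjugacy invariant. The type $\mathrm{III}$ theory is due to Connes, Narnhofer and Thirring \cite{CNT87}; see \cite{NeSt06} for an account of both.

For commutative Bernoulli shifts, entropy is a complete invariant by the theorem of Ornstein \cite{Orn70}, which Ornstein and Weiss extended to amenable groups \cite{OrWe87}. As far as we know, the corresponding question for the Connes--St\o rmer shifts has remained open. The closest results known to us point toward further invariants. Golodets and Neshveyev \cite{GoNe98} constructed non-conjugate noncommutative K-systems of equal entropy. Popa \cite{Pop06} proved that, over an infinite group with property (T), the group generated by the ratios $p_i/p_j$ is an invariant of the Connes--St\o rmer shift. Over $\Z$, Krieger \cite{Kri83} showed that the same group is an invariant of finitary isomorphisms with finite expected coding time.

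\subsection{Three classification theorems}

Let $G$ be a countably infinite amenable group. For a probability vector $p$ with $d\geq2$ positive entries, put
\[
(\M_p,\omega_p)=\overline{\bigotimes_{G}}\,\bigl(M_d,\operatorname{Tr}(\operatorname{diag}(p)\,\cdot\,)\bigr).
\]
Let $\N_p\subseteq\M_p$ be the centralizer of $\omega_p$, and let $\Gamma_p$ be the multiplicative group generated by the numbers $p_i/p_j$. Two actions of $G$ are \emph{conjugate} if some $\ast$-isomorphism of the algebras intertwines them. In the following statements $p$ and $q$ may have different lengths.

\begin{introtheorem}\label{ThmA}
The shifts on $\N_p$ and $\N_q$ are conjugate if and only if $H(p)=H(q)$.
\end{introtheorem}

\begin{introtheorem}\label{ThmB}
The shifts on $\M_p$ and $\M_q$ are conjugate if and only if $H(p)=H(q)$ and $\Gamma_p=\Gamma_q$.
\end{introtheorem}

Now let $G=\Z$, and let $J$ be a primitive nonnegative integer matrix with Perron--Frobenius eigenvalue $\lambda_J>1$. Pairs of paths in the graph of $J$, indexed by $[-n,n]$ and having common endpoints, give matrix units for a two-sided AF-algebra \cite{Kri80}. Let $\N_J$ be its weak closure in the trace representation.

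\begin{introtheorem}\label{ThmC}
The shifts on $\N_J$ and $\N_{J'}$ are conjugate if and only if $\lambda_J=\lambda_{J'}$. The shift on $\N_J$ is conjugate to the shift on $\N_p$ whenever $H(p)=\log\lambda_J$.
\end{introtheorem}

All three are instances of Theorem \ref{ThmMain}.

\subsection{Outline of the proof}

Each of these algebras comes from a shift space with an equivalence relation of ``finite changes''. We construct an isomorphism of the shift spaces which preserves this relation. The usual proofs of Ornstein's theorem improve a coding by a correction which depends on a whole long name. Changing one input symbol may then alter the correction at every stage, so the relation is lost in the limit. Our corrections leave most finite changes undisturbed.

To arrange this, we write the space as a bundle of independent finite coordinates over a factor (Chapter \ref{Prod}). Chapter \ref{Loc} passes from one such description to another, which has a base of very small entropy, contains most finite changes, and retains most of the old coordinates. Chapter \ref{Std} converts the remaining coordinates into fair bits and a sparse family of copies of one further block. In Chapter \ref{Class}, the two small bases are identified by the Ornstein--Weiss theorem, and the bits are rearranged so that the new isomorphism is close to the previous one.

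Several ingredients have well-known sources. Rare patterns are used as markers as in Keane and Smorodinsky \cite{KeSm79}. Extracting fair bits from classes of equally likely words goes back to von Neumann and Elias \cite{Eli72}. That conditioning on a factor of small entropy hardly affects an independent process is the extremality property of Ornstein theory, which we use through Marton's inequality \cite{Mar96}. The passage to the limit is an approximate intertwining in the manner of Elliott \cite{Ell93}.

\mainmatter
\part{\label{PartI}The Algebras and Their Invariants}

\chapter{\label{Gibbs}Gibbs measures and fixed-point algebras}

Throughout, $G$ is a countably infinite amenable group with identity $e$. Actions on measure spaces preserve a probability measure on a standard Borel space. We ignore null sets, and we identify a factor with its invariant $\sigma$-algebra. An action is \emph{Bernoulli} if it is isomorphic to the shift on $(A,p)^G$ for a finite set $A$ and a probability vector $p$ with $H(p)>0$.

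Let $A$ be finite, and let $G$ act on $A^G$ by $(gx)_h=x_{hg}$. A function on $A^G$ is \emph{local}, with \emph{window} $K$, if $K$ is finite and the function depends only on $x|_K$. Its value at $gx$ then depends only on $x|_{Kg}$. Fix a local function $f\colon A^G\to[0,\infty)$ and a local function $c$ with values in an abelian group, with a common window $K\ni e$. Put
\[
X=\{x\in A^G\mid f(gx)>0\text{ for all }g\in G\}.
\]
If $x,x'\in X$ differ in finitely many places, put
\begin{equation}\label{eqCocycles}
\delta(x,x')=\prod_{g}\frac{f(gx')}{f(gx)},\qquad
c(x,x')=\sum_g\bigl(c(gx')-c(gx)\bigr).
\end{equation}
An invariant probability measure $\mu$ on $X$ is a \emph{Gibbs measure} if, given $x$ outside any finite set, the conditional probabilities of its completions in $X$ stand in the ratios $\delta$. Define
\[
E=\{(x,x')\in X\times X\mid x,x'\text{ differ in finitely many places and }c(x,x')=0\}.
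\]
This is a countable, nonsingular, $G$-invariant equivalence relation with Radon--Nikodym cocycle $\delta$. For $G=\Z$, relations of this kind were studied in \cite{PeSc97}. We write $[E]$ for the group of nonsingular automorphisms of $X$ with graph in $E$.

\begin{definition}
We call $(X,\mu,E)$ a \emph{Gibbs system} if the action of $G$ on $(X,\mu)$ is Bernoulli. Its entropy is denoted by $h=h(X)$. The set of values which $\delta$ takes on non-null subsets of $E$ is denoted by $\Lambda$.
\end{definition}

For a finite set $S\subseteq G$, put
\begin{equation}\label{eqInterior}
S^{\circ}=\{g\in S\mid KK^{-1}g\subseteq S\}.
\end{equation}
Every window $Kg$ which meets $S^\circ$ lies in $S$. Let $u,u'$ be patterns on $S$, of positive measure, which agree outside $S^\circ$. Replacing $u$ by $u'$ gives constant values in \eqref{eqCocycles}. We write $u\sim u'$ if the value of $c$ is $0$. The involution of $X$ which interchanges $u$ and $u'$ is then called an \emph{exchange}. The graphs of the exchanges cover $E$, so $\Lambda$ is the set of ratios $\mu[u']/\mu[u]$ with $u\sim u'$.

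By mixing, distant translates of two such patterns occur together with positive probability. Hence $\Lambda$ is a group. It lies in the group generated by the finitely many nonzero values of $f$, so it is free abelian of finite rank.

Let $\M(E)$ be the von Neumann algebra of $E$ \cite{FeMo77}, and let $\omega$ be its faithful normal state defined by $\mu$. The group $G$ acts on $\M(E)$, preserving $\omega$ and the diagonal $L^\infty(X,\mu)$.

\begin{theorem}\label{ThmMain}
Let $(X,\mu,E)$ and $(X',\mu',E')$ be Gibbs systems over $G$. The following conditions are equivalent.
\begin{enumerate}
\item The actions of $G$ on $\M(E)$ and $\M(E')$ are conjugate.
\item $h=h'$ and $\Lambda=\Lambda'$.
\item There is a $G$-equivariant isomorphism $(X,\mu)\to(X',\mu')$ which maps $E$ onto $E'$.
\end{enumerate}
\end{theorem}

The implication (iii)$\Rightarrow$(i) is immediate. We prove (i)$\Rightarrow$(ii) in Chapter \ref{Inv}, and (ii)$\Rightarrow$(iii) in Chapters \ref{Prod}--\ref{Class}. First we deduce the theorems of the Introduction.

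\begin{example}\label{ExaProduct}
Let $A=\{1,\dots,d\}$, $f(x)=p_{x_e}$ and $\mu=p^G$, so that $h=H(p)$. If $c=0$, then $\M(E)=\M_p$ and $\Lambda=\Gamma_p$. If $c=\log f$, then $E$ is the kernel of $\delta$. In that case $\M(E)$ is the fixed-point algebra $\N_p$ of the modular group, and $\Lambda=\{1\}$. This gives Theorems \ref{ThmA} and \ref{ThmB}. The fixed-point algebra of any closed subgroup of the gauge group $\mathbb{T}^d$ is also covered: let $c(x)$ be the restriction to that subgroup of the coordinate character with index $x_e$.
\end{example}

\begin{example}
Let $G=\Z$, and let $A$ be the set of edges of the graph of $J$. Put $f(x)=1$ if the edge $x_1$ can follow $x_0$, and $f(x)=0$ otherwise, and put $c=0$. The Parry measure is a Gibbs measure of entropy $\log\lambda_J$, and it is Bernoulli by \cite{FrOr70}. Here $\M(E)=\N_J$ and $\Lambda=\{1\}$. This gives Theorem \ref{ThmC}.
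\end{example}

\chapter{\label{Inv}The invariants $h$ and $\Lambda$}

For Bernoulli shifts over $\Z$, the invariance of $h$ is the result of \cite{CoSt75,CNT87}. We include a version of the argument which covers our setting. The inequalities for quantum entropy which we use can be found in \cite{OhPe93}.

\begin{proof}[Proof of \textup{(i)$\Rightarrow$(ii)} in Theorem \textup{\ref{ThmMain}}]
The standard Hilbert space of $\M(E)$ is $L^2(E)$. Decompose it according to the finite set on which $x$ and $x'$ differ. The summands for nonempty sets are permuted by $G$ with infinite orbits, and $G$ is ergodic on $X$. So the invariant vectors form a line. Hence $\omega$ is the only invariant normal state, and any conjugacy preserves it. The modular operator is multiplication by $\delta^{\pm1}$, with point spectrum $\Lambda$. Thus $\Lambda=\Lambda'$.

Identify the two algebras by the conjugacy. For finite $S$, let $\M_S\subseteq\M(E)$ be spanned by the matrix units of the pairs $u\sim u'$ of patterns on $S$. These finite-dimensional algebras increase with $S$, have weakly dense union, and are invariant under the modular group. The restriction of $\omega$ to $\M_S$ is diagonal, so its von Neumann entropy is $H_\mu(x|_S)$.

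Let $P_a$, $a\in A'$, be the projection given by $\{x'_e=a\}$. These projections lie in the centralizer, and their translates commute and have joint law $\mu'$. Given $0<\varepsilon<\frac12$, choose $S$ so large that the conditional expectations $Q_a$ of the $P_a$ onto $\M_S$ satisfy $\sum_a\omega(P_aQ_a)>1-\varepsilon$.

For finite $F$, let $u$ be the random pattern $x'|_F$, with projections $P_u$. Consider the ensemble of states $\omega(P_u\,\cdot\,)/\mu'[u]$ on $\M_{SF}$. Its average is $\omega$, so its Holevo quantity satisfies
\[
H(u)-H(u\mid\M_{SF})\leq H_\mu(x|_{SF}).
\]
Strong subadditivity gives $H(u\mid\M_{SF})\leq\sum_{g\in F}H(u_g\mid\M_{SF})$. A translate of the measurement $(Q_a)$ lies in $\M_{SF}$ and predicts $u_g$ with error probability less than $\varepsilon$. By the Holevo and Fano inequalities, each term of the sum is therefore at most $H(\varepsilon,1-\varepsilon)+\varepsilon\log|A'|$. Divide by $|F|$, let $F$ run through a F\o lner sequence, and let $\varepsilon\to0$. This gives $h'\leq h$, and equality follows by symmetry.
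\end{proof}

\part{\label{PartII}Construction of Isomorphisms}

\chapter{\label{Prod}Product structures}

In this chapter $(X,\mu)$ is any Bernoulli action. We use the following known results.

\begin{enumerate}
\item[(F1)] Bernoulli actions of equal entropy are isomorphic, and every free factor of a Bernoulli action is Bernoulli \cite{OrWe87}. In particular a free factor has positive entropy.

\item[(F2)] The orbit relation of a free factor $Y$ is an increasing union of finite measurable equivalence relations \cite{OrWe80}. The $n$'th of these partitions $G$ into finite \emph{tiles}, depending equivariantly on $y\in Y$, and the tiles $T_n(x)$ containing $e$ increase to $G$. For integrable $a$, the averages $|T_n|^{-1}\sum_{g\in T_n}a(gx)$ have the same integral as $a$. They converge to it in $L^1$, by the reverse martingale theorem.

\item[(F3)] For a factor $Y$ one has $h(X)=h(Y)+h(X\mid Y)$ \cite{WaZh92}. If the translates of a countable-valued function $a$ generate $X$ over $Y$, then $h(X\mid Y)\leq H(a\mid Y)$. The same holds with any factor in place of $X$.

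\item[(F4)] A probability measure $q$ on $A^U$, with $A$ and $U$ finite, can be coupled with a product measure $p^U$ so that the expected fraction of disagreeing coordinates is at most $\bigl(D(q\,\|\,p^U)/|U|\bigr)^{1/2}$. Here $D$ is relative entropy \cite{Mar96}.

\item[(F5)] In a nontrivial mixing action, almost every point has the same stabilizer, and this is a finite normal subgroup \cite{Tuc15}.
\end{enumerate}

The \emph{density} of an equivariant random subset of $G$ is the probability that it contains $e$. Equivariant bijections preserve total density. Conversely, if two countable families of $Y$-measurable equivariant subsets have the same finite total density, their disjoint unions can be matched by a $Y$-measurable equivariant bijection. This is the usual exhaustion argument, based on ergodicity.

We shall often choose, for each tile, one of countably many objects. To do so, select a root in each tile measurably, translate the root to $e$, and take the first suitable object in a fixed enumeration. Such choices are measurable and equivariant.

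\begin{definition}
A \emph{product structure} $P$ on $X$ consists of a free factor $Y$, called the \emph{base}, a countable index set $I$, and for each $i\in I$:
\begin{enumerate}
\item a $Y$-measurable set $D_i\subseteq X$ of positive measure;
\item a finite probability space $(F_i,\nu_i)$ without null points, called a \emph{block};
\item a measurable map $\xi_i\colon D_i\to F_i$.
\end{enumerate}
The \emph{sites} of $x$ are the pairs $(g,i)$ with $gx\in D_i$. Such a site is located at $g$, and its \emph{coordinate} is $\xi_i(gx)$. We require that, given $Y$, the coordinates are independent with laws $\nu_i$, and that $y$ and the coordinates together determine $x$.
\end{definition}

Thus each fiber over $Y$ is a product of blocks. By (F3) and conditional independence,
\begin{equation}\label{eqEntropy}
h(X)=h(Y)+\sum_i\mu(D_i)H(\nu_i).
\end{equation}

For a permutation $\kappa$ of $F_i$, let $t_{i,\kappa}$ be the nonsingular automorphism which applies $\kappa$ to the coordinate at $(e,i)$ and is the identity outside $D_i$. We call these maps the \emph{moves} of $P$. Their conjugates under $G$ generate the relation $E_P$ of lying in the same fiber and differing in finitely many coordinates. The Radon--Nikodym cocycle of $E_P$ is the product of the ratios of the weights $\nu_i$. The \emph{defect} of a nonsingular automorphism $t$ is
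\[
\df(t,P)=\mu\{x\mid(x,tx)\notin E_P\}.
\]

We use two operations on product structures. Both are always carried out by equivariant rules which are measurable with respect to the base.

\emph{Regrouping.} Sites may be relocated. Finitely many sites may be merged into one, whose block is the product of theirs. A block may be identified with a product and replaced by its factors. None of this changes $Y$ or $E_P$.

\emph{Splitting.} Partition the block at each site. Adjoin to the base the name of the cell which contains the coordinate, and take that cell, with normalized measure, as the new block. To \emph{drop} a block is to split it into singletons and delete the site.

After finitely many operations, each original coordinate is a function of the new base and of finitely many new coordinates, at sites determined by the new base.

\begin{lemma}\label{LemMoves}
Let $P$ be a product structure and $t$ a nonsingular automorphism of $X$.
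\begin{enumerate}
\item If $\df(s,P_n)\to0$ for every move $s$ of $P$, then $\limsup\df(t,P_n)\leq\df(t,P)$.
\item Let $\Theta_n$ be equivariant automorphisms of $(X,\mu)$ converging weakly to the identity. If $\mu\{\Theta_ns\neq s\Theta_n\}\to0$ for every move $s$ of $P$, then
\[
\limsup\mu\{\Theta_nt\neq t\Theta_n\}\leq\df(t,P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the hypothesis passes to conjugates of moves under $G$. By nonsingularity it then passes to the countable group which these conjugates generate. The set $\{x\mid(x,tx)\in E_P\}$ is a disjoint union of sets $C_k$, on each of which $t$ agrees with an element $s_k$ of this group. This proves (i). For (ii), note that $\Theta_ntx=t\Theta_nx$ whenever $x$ and $\Theta_nx$ both lie in $C_k$ and $\Theta_ns_kx=s_k\Theta_nx$.
\end{proof}

The next lemma adjusts densities exactly.

\begin{lemma}\label{LemTrim}
Let $P$ have a finite index set, let $\cT$ be a finite set of nonsingular automorphisms, and let $0<\eta<1$. Suppose $(1-\eta)\mu(D_i)\leq d_i\leq\mu(D_i)$ for all $i$. By dropping blocks one can obtain a product structure $P'$ with densities $d_i$ such that $\df(t,P')\leq\df(t,P)+2\eta$ for $t\in\cT$.
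\end{lemma}

\begin{proof}
Use the $n$'th tiling of the base. The $\sigma$-algebra of sets which are invariant under the $n$'th finite relation is atomless. So it contains an increasing family $B_s$, $0\leq s\leq1$, with $\mu(B_s)=s$. Choose $s_i$ with $\mu(D_i\cap B_{s_i})=\mu(D_i)-d_i$, and drop the blocks of index $i$ over $B_{s_i}$. By (F2), $\mu(D_i\cap B_s)=s\mu(D_i)+o(1)$ uniformly in $s$ as $n\to\infty$. Thus $s_i\leq\eta+o(1)$.

Suppose $(x,tx)\in E_P$. Outside a set of measure $o(1)$, the sites at which these points differ are all located in $T_n(x)$. None of them is dropped unless $x\in B_{\max s_i}$. Take $n$ large.
\end{proof}

\chapter{\label{Loc}Markers and localization}

From now on $(X,\mu,E)$ is a Gibbs system. The tilings which we need must be read from $x$ itself, but they should seldom react to a finite change of $x$.

\begin{lemma}\label{LemMarkers}
There are local functions $w_k$ on $X$ which generate free factors $W_1\supseteq W_2\supseteq\cdots$ with $h(W_k)\to0$, and such that, for each $t\in[E]$, the probability that $x$ and $tx$ have the same image in $W_k$ tends to $1$.
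\end{lemma}

\begin{proof}
Put $w_0(x)=x_e$, and suppose $w_k$ is defined. Call a set \emph{admissible} if it has positive measure and depends on finitely many of the values $w_k(gx)$. Every admissible set contains admissible sets $B$ for which the product of $\mu(B)$ and the size of a window for $1_B$ is arbitrarily small. Indeed, intersect it with many distant translates of a fixed admissible set of measure at most $\frac12$. By mixing, the measure stays positive and decreases geometrically, while the window grows linearly.

Choose one such set $B_e$. By (F5), the factor generated by $1_{B_e}$ has a finite common stabilizer $N$. For $g\in N\setminus\{e\}$, freeness of $W_k$ gives an admissible set $C$ with $C\cap gC=\varnothing$. Choose a set $B_g\subseteq C$ as above. Let $w_{k+1}=(1_{B_g})_{g\in N}$. The common stabilizer of the resulting factor lies in $N$ and contains no $g\neq e$. So this factor is free.

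We may arrange that $H(w_{k+1})<2^{-k}$, and that the sum of the above products over $g\in N$ is less than $2^{-k}$. For finite $S\subseteq G$, the probability that $x$ has an occurrence of some $B_g$ whose window meets $S$ is then less than $2^{-k}|S|$. Suppose $x$ and $tx$ agree outside $S$ and neither has such an occurrence. Then they have the same image in $W_{k+1}$. The last assertion follows, since $t$ is nonsingular.
\end{proof}

Fix these factors $W_k$, and call them the \emph{markers}.

\begin{definition}
A product structure $P$ with base $Y$ is \emph{tame} if $Y$ contains some $W_k$, if $E_P\subseteq E$, and if there are $Y$-measurable finite sets $S_i(x)\subseteq G$ such that $t_{i,\kappa}x$ agrees with $x$ outside $S_i(x)$ for all $\kappa$. The \emph{support} of the site $(g,i)$ is $S_i(gx)g$.
\end{definition}

Regrouping and splitting preserve tameness. In a tame structure, all ratios of weights within a block lie in $\Lambda$. Call a family of blocks \emph{rich} if these ratios generate $\Lambda$ and some block has more than one point. A rich family has a finite rich subfamily.

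\begin{definition}\label{DefFollows}
Let $P$ have base $Y$ and a finite index set $I$, and let $\alpha$ be a finite-valued $Y$-measurable function. Let $Q$ be a product structure with base $Z$, whose index set contains $I$, with the same blocks $F_i$ as $P$ for $i\in I$. Call the sites of $Q$ with index in $I$ \emph{old}, and the other sites \emph{new}. We say that $Q$ \emph{follows $(P,\alpha)$ up to $\eta$} if the following two conditions hold.
\begin{enumerate}
\item Each old site has an \emph{address} in $G$, assigned equivariantly. The address is determined by $z$ and the coordinates at a finite set of new sites, and this set is determined by $z$. Distinct old sites with the same index have distinct addresses.
\item There is a function $\hat\alpha$ of $z$ and the new coordinates such that, for $x$ outside a set of measure less than $\eta$, we have $\hat\alpha(x)=\alpha(x)$ and the following holds for each $i\in I$. There is an old site with index $i$ and address $e$ if and only if $x\in D_i$. In that case its coordinate is $\xi_i(x)$, and applying any $\kappa$ to this coordinate turns $x$ into $t_{i,\kappa}x$.
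\end{enumerate}
Here $D_i$, $\xi_i$ and $t_{i,\kappa}$ refer to $P$.
\end{definition}

The old sites of index $i$ have the same density as their addresses, and this is within $\eta$ of $\mu(D_i)$. The property is unaffected by relocating sites, or by operations on the new blocks. Dropping old blocks of total density $\eta'$ replaces $\eta$ by $\eta+\eta'$.

\begin{proposition}\label{ProLocal}
Let $P$ be tame, with $I$ and $\alpha$ as above. Let $\cT\subseteq[E]$ be finite, and let $\eta>0$. There is a tame product structure $Q$, with base $Z$, which follows $(P,\alpha)$ up to $\eta$, whose new blocks are rich, and which satisfies
\[
h(Z)<\eta,\qquad\df(t,Q)<\eta\quad(t\in\cT).
\]
\end{proposition}

\begin{proof}
Add to $\cT$ finitely many nontrivial exchanges whose ratios generate $\Lambda$. Decrease $\eta$ so that it is smaller than $h(X)$ and smaller than the measures of the cylinders which they interchange. Choose $k$ so large that $W_k\subseteq Y$, that $h(W_k)<\eta/2$, and that each $t\in\cT$ changes the image in $W_k$ with probability less than $\eta/2$. Enlarge $K$ so that it is also a window for $w_k$, and use this $K$ in \eqref{eqInterior}. Take the $n$'th tiling of $W_k$. All limits below are for $n\to\infty$.

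\emph{Step 1: a structure with one block for each tile.} Let $Z_0$ be the factor which records the image of $x$ in $W_k$, the symbols of $x$ outside the interiors $T^\circ$ of the tiles, and, for each tile $T$, the sum of $c(gx)$ over the $g$ such that $Kg$ meets $T^\circ$. This sum has at most $(|T|+1)^{|A|^{|K|}}$ possible values. Since $|T_n|\to\infty$ and $\mu\{e\notin T_n^\circ\}\to0$, (F3) gives
\[
h(Z_0)\leq h(W_k)+o(1).
\]

Let $F_T$ be the set of patterns on $T^\circ$ which can be substituted into $x$ without leaving $X$ or changing $z_0$. A window which meets $T^\circ$ lies in $T$, and so it meets no other interior. Therefore $F_T$, and the ratios $\delta$ on it, depend only on $z_0$. Substitutions in different tiles can be made independently, and their ratios multiply. Let $\nu_T$ be the probability measure on $F_T$ with these ratios.

By the Gibbs property, given $z_0$ and the patterns in all other tiles, the patterns in finitely many tiles are independent with laws $\nu_T$. Hence, given $z_0$ alone, all the patterns are independent with these laws. We obtain a tame product structure $Q_0$ with base $Z_0$ and blocks $F_T$.

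If $x$ and $tx$ have the same image in $W_k$ and differ only in $T_n^\circ$, then $(x,tx)\in E_{Q_0}$. Thus $\df(t,Q_0)<\eta/2+o(1)$ for $t\in\cT$. By the choice of $\cT$ and $\eta$, and by \eqref{eqEntropy}, the blocks of $Q_0$ are rich for large $n$.

\emph{Step 2: boxes.} Call a site of $P$ \emph{inner} for the tile $T$ if it is located in $T$ and its support lies in $T^\circ$. Changing the coordinates at inner sites preserves $y$. It therefore preserves the markers, the tiling, and the set of inner sites. It changes $x$ only on $T^\circ$, and it stays within $E$.

So, when $z_0$ and the symbols outside $T^\circ$ are fixed, these changes partition $F_T$ into \emph{boxes}. Each box is a copy of the product of the blocks at its inner sites. The measure $\nu_T$ on a box is proportional to the product measure, because both have the ratios $\delta$.

The boxes depend on the symbols outside $T$, and we now remove this dependence. Let $\chi(x)$ record $\alpha(x)$, the set of $i$ with $x\in D_i$, and, for these $i$, the set $S_i(x)$, the coordinate $\xi_i(x)$, and the restrictions of all $t_{i,\kappa}x$ to $S_i(x)$. This function has countably many values. The \emph{chart} of $T$ is the function
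\[
(u,g)\longmapsto\chi(gx^u),\qquad u\in F_T,\quad g\in T,
\]
where $x^u$ is $x$ with $u$ substituted on $T^\circ$. The chart determines the boxes, their coordinates and their moves. Given $z_0$, it is independent of $x|_{T^\circ}$.

Define the distance between two charts as the probability that they differ at $(u,g)$, where $u$ has law $\nu_T$ and $g$ is uniform in $T$. Given $z_0$, choose for each tile one chart of positive conditional probability. Choose it so that its expected distance from the true chart is at most the expected distance between two conditionally independent copies of the true chart. Let $\hat\chi(x)$ be the value of the chosen chart of $T_n(x)$ at $(x|_{T_n^\circ},e)$. Averaging over the tile gives
\begin{equation}\label{eqChart}
\mu\{\hat\chi\neq\chi\}\leq\operatorname{Prob}\{\chi(x)\neq\chi(\tilde x)\}.
\end{equation}
Here $\tilde x$ has the same $z_0$ as $x$, agrees with $x$ on $T_n(x)$, and is conditionally independent of $x$ on the other tiles. Both $x$ and $\tilde x$ have law $\mu$, and $\chi$ can be approximated in measure by local functions. So the right side of \eqref{eqChart} tends to $0$. From now on, boxes and inner sites are those of the chosen charts.

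\emph{Step 3: factoring the blocks.} Fix $\theta>0$ with $|I|\theta<\eta/2$ and $\theta<1$, and put
\[
m_i=\lfloor(1-\theta)\mu(D_i)|T|\rfloor.
\]
Call a box \emph{large} if it has at least $m_i$ inner sites of index $i$, for every $i\in I$. By \eqref{eqChart} and (F2), the number of inner sites of index $i$ in $T_n$, divided by $|T_n|$, tends in measure to $\mu(D_i)$. So the box containing $x|_{T_n^\circ}$ is large with probability tending to $1$.

In each large box, keep the first $m_i$ inner sites of index $i$, and cut the box into sub-boxes by fixing the coordinates at the other inner sites. The union of the large boxes, with normalized measure, is then isomorphic to
\begin{equation}\label{eqFactor}
\bar F_T\times\prod_{i\in I}F_i^{m_i},
\end{equation}
where $\bar F_T$ is the set of sub-boxes, weighted by their masses. Split $F_T$ into this union and its complement, and replace the union by the factors in \eqref{eqFactor}. As an exception, leave untouched a family of tiles of density $o(1)$ whose blocks are rich. Here the density of a family of tiles means that of their union. Call the result $Q$.

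The old sites are the factors $F_i$ in \eqref{eqFactor}, located at distinct points of $T$ for each $i$. The address of such a factor is the location of the corresponding kept site, and it is determined by $z$ and the coordinate in $\bar F_T$. All other blocks are new, and they are rich. Let $\hat\alpha$ be the first component of $\hat\chi$. It is constant on boxes, so it depends only on $z$ and the new coordinates.

The addresses of index $i$ have density $(1-\theta)\mu(D_i)+o(1)$. Where $\hat\chi=\chi$ and $e$ is such an address, we have $x\in D_i$, and the coordinate and the moves agree with those of $P$. Hence condition (ii) of Definition \ref{DefFollows} fails on a set of measure at most $|I|\theta+o(1)$.

The splitting adds at most one binary label for each tile, so $h(Z)\leq h(Z_0)+o(1)$. Both $x$ and $tx$ lie in large boxes at $T_n$ with probability tending to $1$. The estimate of Step 1 therefore also gives $\df(t,Q)<\eta/2+o(1)$. Take $n$ large.
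\end{proof}

\chapter{\label{Std}Reduction to standard blocks}

The new blocks in two different systems need not resemble one another. In this chapter we replace them by blocks of two common kinds. This is the only place where the equality $\Lambda=\Lambda'$ is used.

Fix a basis $\gamma_1,\dots,\gamma_r>1$ of $\Lambda$, where $r=0$ is allowed, and write $\gamma^k=\prod_j\gamma_j^{k_j}$ for $k\in\Z^r$. A \emph{$\Lambda$-space} is a finite probability space whose weights are positive and have all their ratios in $\Lambda$. A \emph{copy} of a $\Lambda$-space is a subset which is isomorphic to it after normalization. A \emph{bit} is the uniform space $\{0,1\}$.

\begin{lemma}\label{LemReservoir}
Given $L\in\mathbb{N}$ and $\varepsilon>0$, there are $\Lambda$-spaces $B$ and $V$ with the following property. Let $C$ be any $\Lambda$-space with weights proportional to $\gamma^{k(u)}$, where $k(u)\in\{0,\dots,L-1\}^r$. Then $B$ can be partitioned into sets $B'$ such that each $C\times B'$ contains a copy of $V\times\{0,1\}^n$, for some $n\geq0$, of relative measure greater than $1-\varepsilon$.
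\end{lemma}

\begin{proof}
Choose $0<\theta<1$ and $N>L$ with $(1-L/N)^r(1+\theta)^{-3}>1-\varepsilon$. Choose $b$ so large that the integers $b(k)=\lceil b\gamma^{-k}\rceil$ satisfy
\[
b\leq b(k)\gamma^k\leq(1+\theta)b,\qquad k\in\{0,\dots,N-1\}^r.
\]
Let $B_0$ have $b(k)$ points of weight $\gamma^k$ for each such $k$; we work with unnormalized weights. Let $V$ be the part of $B_0$ with $k\in\{L,\dots,N-1\}^r$. Let $B$ be the product of $B_0$ and a uniform space with $\lceil2/\theta\rceil!$ points.

Given $C$, put $s=\sum_u\gamma^{k(u)}\geq1$. Choose $n\geq0$ with $1/\theta\leq(1+\theta)2^n/s<2/\theta$, and put $q=\lceil(1+\theta)2^n/s\rceil$. Then
\[
q\leq\lceil2/\theta\rceil,\qquad(1+\theta)2^n\leq qs\leq(1+\theta)^22^n.
\]
Partition $B$ into sets $B'$, each the product of $B_0$ and $q$ points. For $k\in\{L,\dots,N-1\}^r$, the number of points of weight $\gamma^k$ in $C\times B'$ is
\[
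q\sum_ub(k-k(u))\geq qsb\gamma^{-k}\geq2^nb(k).
\]
So $C\times B'$ contains a copy of $V\times\{0,1\}^n$. Its weight is at least $2^nb(N-L)^r$. The weight of $C\times B'$ is at most $qs(1+\theta)bN^r\leq(1+\theta)^32^nbN^r$.
\end{proof}

\begin{proposition}\label{ProStandard}
Consider two Gibbs systems with the same group $\Lambda$. In each, let there be given a tame product structure whose indices are divided into old and new ones, with rich new blocks, and a finite subset of the full group. Let $\eta>0$. By regrouping and splitting the new blocks only, one can arrange the following.
\begin{enumerate}
\item Every new block is either a bit or a fixed $\Lambda$-space $V$, which is the same in both systems.
\item The entropies of the bases, and the defects of the given transformations, increase by less than $\eta$.
\item The densities $d_V,d_V'$ of the $V$-blocks are positive and less than $\eta/(1+\log|V|)$, and $|d_V/d_V'-1|<\eta$.
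\end{enumerate}
\end{proposition}

\begin{proof}
We describe the construction in one system. The parameters $L$ and $\varepsilon$ below are chosen to serve both.

By \eqref{eqEntropy} and Lemma \ref{LemMoves}(i), we can drop all but finitely many new indices at an arbitrarily small cost in (ii). Keep a finite rich family, indexed by $I_0$. By Lemma \ref{LemMoves}(i) again, it now suffices to make the increase in entropy, and the defects of the moves with index in $I_0$, arbitrarily small. The old moves will keep defect $0$.

For $i\in I_0$, write the weights of $F_i$ as a constant multiple of $\gamma^{k_i(u)}$. Choose $L$ large and $\varepsilon$ small, depending on these finitely many blocks. Take $B$ and $V$ from Lemma \ref{LemReservoir}.

Some finite product of the blocks $F_i$, $i\in I_0$, with repetitions, contains a copy of $B$. Indeed, every element of $\Lambda$ is a ratio in such a product, so any finite list of relative weights in $\Lambda$ occurs in a larger product. Multiplicities are supplied by the bits $\{(u,v),(v,u)\}\subseteq F_i\times F_i$ with $u\neq v$. Set aside sites of arbitrarily small density, merge them into such products, and split each product into the copy of $B$ and singletons. This produces $B$-blocks of positive density, at an arbitrarily small cost.

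Now let $M$ be large. For each $i\in I_0$, divide the remaining sites of index $i$ into groups of $M$. Merge each group with one $B$-block; there are enough of these when $M$ is large. Drop the unused $B$-blocks. The merged block is $F_i^M\times B$.

For $a\in\{0,\dots,L-1\}^r$, partition $F_i^M$ into cells according to the value of
\[
\bigl\lfloor\bigl(a+k_i(u_1)+\dots+k_i(u_M)\bigr)/L\bigr\rfloor\in\Z^r.
\]
Two points which differ in one coordinate are separated for a fraction $O(1/L)$ of the vectors $a$. Thus we can choose $a$ so that every permutation of $F_i$, applied in the first coordinate, changes the cell with probability $O(1/L)$. By symmetry the same holds in every coordinate. The implied constants depend only on the blocks $F_i$. The number of cells is bounded by a polynomial in $M$.

Lemma \ref{LemReservoir} applies to each cell $C$. Split $F_i^M\times B$ into the sets $C\times B'$. Split each of these into the copy of $V\times\{0,1\}^n$ and singletons. Finally, replace that copy by its factors. This gives (i).

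The groups have total density $\varrho/M$, where $\varrho>0$ is the density of the sites which were grouped. Naming the set $C\times B'$, and recording whether the coordinate lies in the copy, costs entropy $O(M^{-1}\log M)$. Naming the singletons costs at most $\varepsilon\sum_{i\in I_0}\log|F_i|+O(1/M)$.

Consider a move $t$ with index in $I_0$, at a site which was not set aside. The pair $(x,tx)$ belongs to the new relation unless the cell changes, or one of $x$ and $tx$ falls on a singleton at this group. These events have probability $O(1/L)+O(\varepsilon)$, with constants depending only on the blocks $F_i$. This proves (ii).

Finally, $(1-\varepsilon)\varrho/M\leq d_V\leq\varrho/M$, and similarly in the second system. Choose both $M$ and $M'$ large, with $M/M'$ close to $\varrho/\varrho'$. This gives (iii).
\end{proof}

\chapter{\label{Class}Complete classification}

Let $(X,\mu,E)$ and $(X',\mu',E')$ be Gibbs systems with $h=h'$ and $\Lambda=\Lambda'$. A \emph{matched pair} $(\Phi,P)$ consists of an equivariant isomorphism $\Phi\colon(X,\mu)\to(X',\mu')$ and a tame product structure $P$ on $X$, with finite index set, whose image $\Phi P$ is tame on $X'$. By (F1) a matched pair exists: take any $\Phi$, and let $P$ have base $X$ and no sites.

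\begin{proposition}\label{ProImprove}
Let $(\Phi,P)$ be a matched pair, and let $\alpha$ be a finite-valued function of the base $Y$ of $P$ which determines the sets $D_i$. Let $\cT\subseteq[E]$ and $\cT'\subseteq[E']$ be finite, and let $\varepsilon>0$. There is a matched pair $(\Psi,R)$ with the following properties.
\begin{enumerate}
\item $\df(t,R)<\varepsilon$ for $t\in\cT$, and $\df(t',\Psi R)<\varepsilon$ for $t'\in\cT'$.
\item Outside a set of measure less than $\varepsilon$, the automorphism $\Theta=\Phi^{-1}\Psi$ satisfies
\[
\alpha(\Theta x)=\alpha(x),\qquad\xi_i(\Theta x)=\xi_i(x)\ \text{ if }x\in D_i,\qquad\Theta t_{i,\kappa}x=t_{i,\kappa}\Theta x
\]
for all indices $i$ and all moves $t_{i,\kappa}$ of $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\zeta$ be a finite-valued function on $X$ whose translates are independent and generate, and let $p$ be its law. Choose a finite set $K_0\subseteq G$, and a function $\alpha_0$ of $(\zeta(gx))_{g\in K_0}$, with $\mu\{\alpha_0\neq\alpha\}<\varepsilon/4$. Transport $\alpha$, $\alpha_0$ and $\zeta$ to $X'$ by $\Phi$, and mark the transported functions with primes. Let $\eta>0$ be small. Constants in $O(\,\cdot\,)$ depend only on $P$ and $K_0$.

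\emph{Step 1: equal densities.} Apply Proposition \ref{ProLocal} to $(P,\alpha)$ and to $(\Phi P,\alpha')$, and then apply Proposition \ref{ProStandard}. In both systems the base has entropy $O(\eta)$, the old sites of index $i$ have density $\mu(D_i)+O(\eta)$, and the $V$-blocks contribute $O(\eta)$ to \eqref{eqEntropy}. Compare this with \eqref{eqEntropy} for $P$. In both systems the bits have density
\[
h(Y)/\log2+O(\eta),
\]
and $h(Y)>0$ by (F1).

Relocate the bits so that they are divided equally among a fixed number, greater than $h/\log2$, of indices. Put the $V$-blocks on one index. The two structures now have the same finite index set and the same blocks, and corresponding densities have ratio $1+O(\eta)$. Use Lemma \ref{LemTrim} to reduce each density to the smaller of its two values.

We obtain tame structures $R$ and $R'$ with equal densities. They follow $(P,\alpha)$ and $(\Phi P,\alpha')$ up to $O(\eta)$, and the given transformations have defect $O(\eta)$. By \eqref{eqEntropy}, their bases have the same entropy, and this is $O(\eta)$. By (F1) the bases are isomorphic. Identify both with one space $Z$, and relocate the sites of $R'$ so that they coincide with those of $R$. Thus $X$ and $X'$ are now both identified with the same bundle of products over $Z$.

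We shall define $\Psi$ to be the identity on $Z$, and to act on each tile $U$ of the $n$'th tiling of $Z$ by a measure-preserving bijection of the product of the blocks located in $U$. Any such $\Psi$ is an equivariant isomorphism. Moreover $\Psi R$ is a regrouping of $R'$, so $(\Psi,R)$ is a matched pair, and (i) holds for small $\eta$. It remains to choose the bijections so that (ii) holds. Limits below are for $n\to\infty$.

\emph{Step 2: the new coordinates.} Let $U=T_n$. Write $v$ for the list of $V$-coordinates in $U$, and $\sigma$ for the list of bits in $U$. The function $\hat\alpha$ of Definition \ref{DefFollows} depends only on $z$ and the new coordinates. By martingale convergence there are therefore functions $\alpha_n$ on $X$ and $\alpha_n'$ on $X'$, depending only on $(z,v,\sigma)$, which differ from $\alpha$ and $\alpha'$ with probability $O(\eta)+o(1)$. For $g\in U$, the value $\alpha_n(gx)$ also depends only on $(z,v,\sigma)$.

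Given $(z,v)$, define the \emph{cost} of a pair $(\sigma,\sigma')$ as the fraction of $g\in U$ with $\alpha_n(gx)\neq\alpha_n'(gx')$, where $x$ has bits $\sigma$ and $x'$ has bits $\sigma'$. Choose a permutation $\beta$ of the lists of bits which minimizes the mean cost of $(\sigma,\beta\sigma)$. Let $\Psi$ act on the new coordinates of the tile by $(v,\sigma)\mapsto(v,\beta\sigma)$. By (F2), the probability that $\alpha_n(x)\neq\alpha'_n(\Psi x)$ is the expectation of the minimal mean cost. We now estimate this.

Let $q_{z,v}$ be the conditional law of $\zeta_U=(\zeta(gx))_{g\in U}$ given $(z,v)$. We claim that
\begin{equation}\label{eqDivergence}
\mathbb{E}\bigl[D(q_{z,v}\,\|\,p^U)/|U|\bigr]\leq h(Z)+d_V\log|V|=O(\eta).
\end{equation}
By (F2), the expectation of $|U|^{-1}\sum_{g\in U}-\log p(\zeta(gx))$ is $H(p)=h(X)$. Attach the name $\zeta_U$ to the root of each tile. These labels generate $X$ over $Z$, so (F3) gives
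\[
\mathbb{E}\bigl[H(\zeta_U\mid Z=z)/|U|\bigr]\geq h(X)-h(Z).
\]
Conditioning further on $v$ lowers the left side by at most $d_V\log|V|$. This proves \eqref{eqDivergence}. The same estimate holds in $X'$.

For each $(z,v)$, use (F4) to couple the conditional laws of $\zeta_U$ and $\zeta'_U$ through $p^U$. Extend this to a coupling of the conditional laws of $x$ and $x'$. By \eqref{eqDivergence} and Jensen's inequality, the names $\zeta_U$ and $\zeta'_U$ disagree in an expected fraction $O(\sqrt\eta)$ of the places. The expected fraction of $g\in U$ with $K_0g\not\subseteq U$ tends to $0$. So the $\alpha_0$- and $\alpha_0'$-names on $U$ disagree in an expected fraction $O(\sqrt\eta)+o(1)$. The expected cost of this coupling is thus at most
\begin{equation}\label{eqCost}
\varepsilon/2+O(\sqrt\eta)+o(1).
\end{equation}

Given $(z,v)$, both $\sigma$ and $\sigma'$ are uniformly distributed on the same finite set. By Birkhoff's theorem on doubly stochastic matrices, their joint law is a convex combination of permutations. Hence \eqref{eqCost} also bounds the expected cost of $\beta$. It follows that $\mu\{\alpha'(\Psi x)\neq\alpha(x)\}$ has a bound of the same form.

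\emph{Step 3: the old coordinates.} Call an old site in $U$ \emph{enclosed} if the finitely many new sites which determine its address also lie in $U$. Given $(z,v,\sigma)$, we know the addresses of the enclosed sites of $R$. Using $(z,v,\beta\sigma)$, we also know those of $R'$. For each $i$, pair an enclosed site of $R$ with an enclosed site of $R'$ when both have index $i$ and their addresses are equal. Extend this pairing to a bijection between the sites of index $i$ in $U$, depending only on $(z,v,\sigma)$. Let $\Psi$ transfer the old coordinates along these bijections. This completes the definition of a measure-preserving bijection on each tile.

In either system, the probability that $e$ is the address of an old site which is not an enclosed site of $T_n$ tends to $0$. Also $\Psi$ preserves measure. So, outside a set whose measure has a bound of the form \eqref{eqCost}, all of the following hold:
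\begin{itemize}
\item $\alpha'(\Psi x)=\alpha(x)$;
\item both $x$ and $\Psi x$ satisfy condition (ii) of Definition \ref{DefFollows};
\item all their old sites with address $e$ are enclosed sites of $T_n$.
\end{itemize}
For such $x$, we have $x\in D_i$ if and only if $\Psi x\in\Phi D_i$. If this holds, the two sites with index $i$ and address $e$ are paired, so their coordinates agree. The pairing does not depend on the old coordinates. Hence applying $\kappa$ at the first site and then applying $\Psi$ is the same as applying $\Psi$ and then applying $\kappa$ at the second site. That is,
\[
\Psi t_{i,\kappa}x=\Phi t_{i,\kappa}\Phi^{-1}\Psi x.
\]
If $x\notin D_i$, both sides equal $\Psi x$. Choosing first $\eta$ small and then $n$ large gives (ii).
\end{proof}

\begin{proof}[Proof of \textup{(ii)$\Rightarrow$(iii)} in Theorem \textup{\ref{ThmMain}}]
Enumerate the exchanges of the two systems as $t_1,t_2,\dots$ and $t_1',t_2',\dots$. Fix a complete metric for the weak topology on the space of measure isomorphisms $X\to X'$. We construct matched pairs $(\Phi_n,P_n)$ such that, for all $k\leq n$,
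\begin{gather}
\df(t_k,P_n)<2^{-n},\qquad\df(t_k',\Phi_nP_n)<2^{-n},\label{eqInd1}\\
\operatorname{dist}(\Phi_n,\Phi_{n+1})<2^{-n},\label{eqInd2}\\
\begin{aligned}
\mu'\{\Phi_{n+1}t_k\Phi_{n+1}^{-1}\neq\Phi_nt_k\Phi_n^{-1}\}&<2^{-n},\\
\mu\{\Phi_{n+1}^{-1}t_k'\Phi_{n+1}\neq\Phi_n^{-1}t_k'\Phi_n\}&<2^{-n}.
\end{aligned}\label{eqInd3}
\end{gather}

Start with any matched pair $(\Phi_0,P_0)$. Given $(\Phi_n,P_n)$, apply Proposition \ref{ProImprove} with $\varepsilon\to0$, with functions $\alpha$ which increase to generate the base, and with the first $n+1$ exchanges of each system. The resulting automorphisms $\Theta$ commute with $G$, and the translates of the functions $\alpha$ and $\xi_i$ generate $X$. So $\Theta$ tends weakly to the identity. Lemma \ref{LemMoves}(ii) then applies to $t_k$ and to $\Phi_n^{-1}t_k'\Phi_n$. By \eqref{eqInd1}, a sufficiently late term $(\Psi,R)$ can serve as $(\Phi_{n+1},P_{n+1})$.

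By \eqref{eqInd2}, the maps $\Phi_n$ converge weakly to an equivariant isomorphism $\Phi$. Fix $t=t_k$, and put $s_n=\Phi_nt\Phi_n^{-1}$. By \eqref{eqInd3} and the Borel--Cantelli lemma, $s_nx'$ is eventually constant for almost every $x'$. Call its eventual value $sx'$. Since $\Phi_nP_n$ is tame, \eqref{eqInd1} shows that $(x',sx')\in E'$ almost everywhere.

Now $\Phi_nt=s_n\Phi_n$. The left side converges in measure to $\Phi t$, because $t$ is nonsingular. The right side agrees with $s\Phi_n$ outside a set of measure tending to $0$, and $s\Phi_n\to s\Phi$ in measure by Lusin's theorem. Hence $\Phi t=s\Phi$. The graphs of the $t_k$ cover $E$, so $\Phi$ maps $E$ into $E'$. The same argument for $\Phi^{-1}$ gives the opposite inclusion. This completes the proof of Theorem \ref{ThmMain}.
\end{proof}

\chapter{\label{Exa}Examples and further comments}

\begin{example}
Meshalkin's vectors \cite{Mes59}
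\[
p=(\tfrac14,\tfrac14,\tfrac14,\tfrac14),\qquad q=(\tfrac12,\tfrac18,\tfrac18,\tfrac18,\tfrac18)
\]
both have entropy $\log4$. The shifts on $\N_p$ and $\N_q$ are therefore conjugate over every infinite amenable group. Since $\Gamma_p=\{1\}$ and $\Gamma_q=4^{\Z}$, they are not conjugate over any infinite group with property (T) \cite{Pop06}. So Theorem \ref{ThmA} does not extend to all countable groups.
\end{example}

\begin{example}
Let $L_1,\dots,L_d$ be positive integers with greatest common divisor $1$. Let $J$ be the associated incidence matrix of \cite{BJO04}, with Perron--Frobenius eigenvalue $\lambda$, and put $p_j=\lambda^{-L_j}$. The parameter $\tau(v)$, which is used there to distinguish AF-algebras, equals $\sum_jL_jp_j$ \cite[Chapter 14]{BJO04}. Hence
\[
H(p)=\tau(v)\log\lambda,\qquad h(X_J)=\log\lambda,
\]
where $X_J$ is the path space with its Parry measure. Thus $\lambda^{\tau(v)}$ is a complete invariant for the shift on $\N_p$, and $\lambda$ is one for the shift on $\N_J$.

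For instance, $L=(2,2,2,3,3)$ and $L'=(1,3,3,4,4,4,4)$ both have $\lambda=2$, $\tau(v)=\frac94$ and $\Gamma=2^{\Z}$. Their one-sided AF-algebras are not isomorphic, since the dimension groups have ranks $3$ and $4$. By Theorem \ref{ThmB}, the two shifts on the Powers factor of type $\mathrm{III}_{1/2}$ are conjugate. Likewise, the $28$ matrices with $\lambda=2$ in \cite[Chapter 16]{BJO04} give $26$ different AF-algebras, while every one of the shifts on $\N_J$ is conjugate to the tracial shift on $\overline{\bigotimes}_{\Z}M_2$.
\end{example}

\begin{corollary}
If $H(p)=H(q)+H(q')$, then the shift on $\N_p$ is conjugate to the tensor product of the shifts on $\N_q$ and $\N_{q'}$. For $G=\Z$, every Connes--St\o rmer shift has roots of all orders.
\end{corollary}

\begin{proof}
The tensor product comes from the Gibbs system with measure $(q\times q')^G$ and $c=(\log q,\log q')$. It has $\Lambda=\{1\}$, so Theorem \ref{ThmMain} applies. For the second statement, choose $q$ with $H(q)=H(p)/k$. The $k$'th power of the shift on $\N_q$ is the Connes--St\o rmer shift with weights $q^{\otimes k}$.
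\end{proof}

Stepin's co-induction argument \cite{Ste75} carries one implication beyond amenable groups.

\begin{corollary}
Let $G$ be any countable group with an infinite amenable subgroup $G_0$. If $H(p)=H(q)$ and $\Gamma_p=\Gamma_q$, then the shifts of $G$ on $\M_p$ and $\M_q$ are conjugate, and so are the shifts on $\N_p$ and $\N_q$.
\end{corollary}

\begin{proof}
Write the tensor product over $G$ as a tensor product, over the cosets of $G_0$, of copies of the tensor product over $G_0$. Apply on each coset the state-preserving conjugacy given by Theorem \ref{ThmB} for $G_0$. It commutes with $G_0$, so the resulting isomorphism commutes with $G$. It preserves the states, and hence the centralizers.
\end{proof}

\begin{remark}
Theorem \ref{ThmMain} concerns finite alphabets and two-sided shifts. We make no claim about infinite entropy, or about conjugacy of the one-sided endomorphisms $\rho$. The isomorphisms constructed here are measurable, and they are not claimed to be finitary.
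\end{remark}

\backmatter
\begin{thebibliography}{BJKR01}

\bibitem[BJKR01]{BJKR01} O.~Bratteli, P.~E.~T. Jorgensen, K.~H. Kim, and F.~Roush, \emph{Decidability of the isomorphism problem for stationary AF-algebras and the associated ordered simple dimension groups}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1625--1655.

\bibitem[BJO04]{BJO04} O.~Bratteli, P.~E.~T. Jorgensen, and V.~Ostrovs'ky\u{\i}, \emph{Representation theory and numerical AF-invariants: the representations and centralizers of certain states on $\mathcal{O}_d$}, Mem. Amer. Math. Soc. \textbf{168} (2004), no.~797.

\bibitem[Con75]{Con75} A.~Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975), 383--419.

\bibitem[CNT87]{CNT87} A.~Connes, H.~Narnhofer, and W.~Thirring, \emph{Dynamical entropy of $C^*$ algebras and von Neumann algebras}, Comm. Math. Phys. \textbf{112} (1987), 691--719.

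\bibitem[CoSt75]{CoSt75} A.~Connes and E.~St\o rmer, \emph{Entropy for automorphisms of $\mathrm{II}_1$ von Neumann algebras}, Acta Math. \textbf{134} (1975), 289--306.

\bibitem[Eli72]{Eli72} P.~Elias, \emph{The efficient construction of an unbiased random sequence}, Ann. Math. Statist. \textbf{43} (1972), 865--870.

\bibitem[Ell93]{Ell93} G.~A. Elliott, \emph{On the classification of $C^*$-algebras of real rank zero}, J. Reine Angew. Math. \textbf{443} (1993), 179--219.

\bibitem[FeMo77]{FeMo77} J.~Feldman and C.~C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras, I, II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--359.

\bibitem[FrOr70]{FrOr70} N.~A. Friedman and D.~S. Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. \textbf{5} (1970), 365--394.

\bibitem[GoNe98]{GoNe98} V.~Ya. Golodets and S.~Neshveyev, \emph{Non-Bernoullian quantum K-systems}, Comm. Math. Phys. \textbf{195} (1998), 213--232.

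\bibitem[KeSm79]{KeSm79} M.~Keane and M.~Smorodinsky, \emph{Bernoulli schemes of the same entropy are finitarily isomorphic}, Ann. of Math. \textbf{109} (1979), 397--406.

\bibitem[Kri80]{Kri80} W.~Krieger, \emph{On dimension functions and topological Markov chains}, Invent. Math. \textbf{56} (1980), 239--250.

\bibitem[Kri83]{Kri83} W.~Krieger, \emph{On the finitary isomorphisms of Markov shifts that have finite expected coding time}, Z. Wahrsch. Verw. Gebiete \textbf{65} (1983), 323--328.

\bibitem[Mar96]{Mar96} K.~Marton, \emph{Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration}, Ann. Probab. \textbf{24} (1996), 857--866.

\bibitem[Mes59]{Mes59} L.~D. Meshalkin, \emph{A case of isomorphism of Bernoulli schemes}, Dokl. Akad. Nauk SSSR \textbf{128} (1959), 41--44.

\bibitem[NeSt06]{NeSt06} S.~Neshveyev and E.~St\o rmer, \emph{Dynamical entropy in operator algebras}, Springer, Berlin, 2006.

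\bibitem[OhPe93]{OhPe93} M.~Ohya and D.~Petz, \emph{Quantum entropy and its use}, Springer, Berlin, 1993.

\bibitem[Orn70]{Orn70} D.~S. Ornstein, \emph{Bernoulli shifts with the same entropy are isomorphic}, Adv. Math. \textbf{4} (1970), 337--352.

\bibitem[OrWe80]{OrWe80} D.~S. Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions, I: The Rohlin lemma}, Bull. Amer. Math. Soc. \textbf{2} (1980), 161--164.

\bibitem[OrWe87]{OrWe87} D.~S. Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

\bibitem[PeSc97]{PeSc97} K.~Petersen and K.~Schmidt, \emph{Symmetric Gibbs measures}, Trans. Amer. Math. Soc. \textbf{349} (1997), 2775--2811.

\bibitem[Pop06]{Pop06} S.~Popa, \emph{Some rigidity results for non-commutative Bernoulli shifts}, J. Funct. Anal. \textbf{230} (2006), 273--328.

\bibitem[Ste75]{Ste75} A.~M. Stepin, \emph{Bernoulli shifts on groups}, Dokl. Akad. Nauk SSSR \textbf{223} (1975), 300--302.

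\bibitem[Tuc15]{Tuc15} R.~D. Tucker-Drob, \emph{Mixing actions of countable groups are almost free}, Proc. Amer. Math. Soc. \textbf{143} (2015), 5227--5232.

\bibitem[WaZh92]{WaZh92} T.~Ward and Q.~Zhang, \emph{The Abramov--Rokhlin entropy addition formula for amenable group actions}, Monatsh. Math. \textbf{114} (1992), 317--329.

\end{thebibliography}

\chapter*{List of Terms and Symbols}

\begin{center}
\begin{tabular}{lll}
\textbf{Term or symbol} & \textbf{Meaning} & \textbf{Chapter}\\[3pt]
$\M_p$, $\N_p$, $\Gamma_p$ & tensor product, centralizer, ratio group & Introduction\\
$E$, $\delta$ & relation of finite changes, and its cocycle & \ref{Gibbs}\\
$h$, $\Lambda$ & entropy, and the group of values of $\delta$ on $E$ & \ref{Gibbs}\\
exchange & local involution in $[E]$ & \ref{Gibbs}\\
$T_n$ & tile containing $e$ & \ref{Prod}\\
$D_i$, $F_i$, $\xi_i$ & data of a product structure & \ref{Prod}\\
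$t_{i,\kappa}$, $E_P$ & moves, and the relation they generate & \ref{Prod}\\
$\df(t,P)$ & measure of the set where $t$ leaves $E_P$ & \ref{Prod}\\
$W_k$ & marker factors & \ref{Loc}\\
tame, rich, follows & conditions on product structures & \ref{Loc}\\
$B$, $V$ & auxiliary $\Lambda$-spaces & \ref{Std}\\
matched pair & isomorphism with a common tame structure & \ref{Class}
\end{tabular}
\end{center}

\end{document}
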